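\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Sharp Fourier decay on hyperbolic paraboloids]{Sharp Fourier decay of fractal measures on hyperbolic paraboloids via weighted $k$-linear restriction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\beta(\alpha,\mathbb H^{d-1}_m)$ be the optimal decay rate of $L^2$ averages of Fourier transforms of $\alpha$-dimensional measures over the hyperbolic paraboloid in $\R^d$ with $m$ negative principal curvatures. For $d-2m\ge3$ we prove
\[
\beta(\alpha,\mathbb H^{d-1}_m)\ge \alpha-\frac{\alpha-m}{d-2m},\qquad \frac d2\le\alpha\le d-m .
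\]
This improves the bounds of Barron, Erdo\u{g}an and Harris throughout the interior of this interval. It matches their counterexample for $d-m-1\le\alpha\le d-m$, so the exact rate is now known for all $\alpha\ge d-m-1$, in every dimension and signature. The main ingredient is a weighted $k$-linear restriction estimate with the full gain from curvature, valid for every $2\le k\le d$.
\end{abstract}

\maketitle

\section{Introduction}

Let $n=d-1$ and $0\le m\le n/2$. Let $M$ be the diagonal $n\times n$ matrix with $n-m$ entries $1$ and $m$ entries $-1$, and put $Q(\xi)=M\xi\cdot\xi$. Define
\[
\mathbb H^{d-1}_m=\{(\xi,Q(\xi)):|\xi|\le1\},\qquad
Ef(x,t)=\int_{\R^n}e^{i(x\cdot\xi+tQ(\xi))}f(\xi)\,d\xi .
\]
Let $\beta(\alpha)=\beta(\alpha,\mathbb H^{d-1}_m)$ be the supremum of those $\beta$ for which
\[
\int_{\mathbb H^{d-1}_m}|\widehat\mu(R\xi)|^2\,d\sigma(\xi)\le C_\beta R^{-\beta}c_\alpha(\mu),
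\qquad c_\alpha(\mu)=\sup_{z,\,r>0}\frac{\mu(B(z,r))}{r^\alpha},
\]
for all $R>1$ and all probability measures $\mu$ on the unit ball. Replacing $c_\alpha(\mu)$ by the $\alpha$-energy gives the same number \cite[\S2]{BEH}. Throughout,
\[
D=d-2m .
\]

\subsection{Previous results}
For $m\ge1$, Barron, Erdo\u{g}an and Harris \cite[Theorem 1]{BEH} showed that $\beta(\alpha)=\alpha$ for $\alpha\le\frac{d-1}2$ and that $\beta(\alpha)=\alpha-1$ for $\alpha\ge d-m$. Using an example of Du \cite{Du}, they also showed that
\begin{equation}\label{upper}
\beta(\alpha)\le\alpha-\frac{\alpha-m}{d-2m},\qquad d-m-1\le\alpha\le d-m .
\end{equation}
For $\frac{d-1}{2}<\alpha<d-m$, their lower bounds say that $\alpha-\beta(\alpha)$ is at most each of
\begin{equation}\label{old}
1,\qquad \frac12+\Big(\alpha-\frac d2\Big),\qquad \frac12+\frac12\Big(\alpha-\frac d2\Big),\qquad
\max\Big\{\frac{\alpha}{d-j},\frac{\alpha-j}{d-j-m}\Big\},
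\end{equation}
where $j$ is an integer with $0\le j\le d-m-2$. The first two bounds are classical. The third uses the bilinear estimates of Lee \cite{Lee} and Vargas \cite{Var}, and the fourth uses the method of Du and Zhang \cite{DZ}. The theorem of Cao, Li, Miao and Pang \cite{CLMP} on general quadratic manifolds recovers the first, second and fourth. To my knowledge, \eqref{old} has not been improved.

These results determine $\beta$ when $D\le2$. When $D\ge3$ they leave a gap at every $\alpha\in(\frac{d-1}2,d-m)$.

\subsection{New results}
For a measure $\mu$ on $\R^d$, write $[\mu]_\alpha=\sup_{z,\,r\ge1}r^{-\alpha}\mu(B(z,r))$.

\begin{theorem}\label{main}
Let $D=d-2m\ge3$ and $\frac d2\le\alpha\le d-m$. For all $\eps>0$, $R\ge1$, all measures $\mu$, and all $f$ supported in $[-1,1]^n$,
\begin{equation}\label{fractal}
\int_{B(0,R)}|Ef|^2\,d\mu\le C_\eps R^{\frac{\alpha-m}{d-2m}+\eps}[\mu]_\alpha\|f\|_2^2 .
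\end{equation}
Consequently
\begin{equation}\label{new}
\beta(\alpha,\mathbb H^{d-1}_m)\ge\alpha-\frac{\alpha-m}{d-2m},\qquad \frac d2\le\alpha\le d-m,
\end{equation}
and equality holds for $d-m-1\le\alpha\le d-m$.
\end{theorem}

The case $m=0$ is due to Du and Zhang \cite{DZ} and Du \cite{Du}. To compare with \eqref{old} when $m\ge1$, write the exponent as
\begin{equation}\label{S}
S:=\frac{\alpha-m}{D}=\frac12+\frac1D\Big(\alpha-\frac d2\Big)=1-\frac{d-m-\alpha}{D}.
\end{equation}
Let $\frac d2<\alpha<d-m$. Then $S$ is strictly smaller than the first three quantities in \eqref{old}. It is also strictly smaller than the fourth, which is at least $1-\frac{d-m-\alpha}{d-j-m}$ if $j<m$, and at least $1-\frac{d-m-\alpha}{d-m}$ if $j\ge m$. In the first open case, $d=5$ and $m=1$, we obtain
\[
\beta(\alpha,\mathbb H^4_1)=\frac{2\alpha+1}3,\qquad 3\le\alpha\le4,
\]
where the previous lower bound was $3\alpha/4$.

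I do not determine $\beta(\alpha)$ for $\frac{d-1}2<\alpha<d-m-1$. The product construction in \cite[\S4]{BEH} gives $\beta(\alpha,\mathbb H^{d-1}_m)\le m+\beta(\alpha-m,\mathbb H^{D-1}_0)$, and the right side of \eqref{new} equals $m+\frac{D-1}{D}(\alpha-m)$. Hence any improvement of \eqref{new} would improve the Du--Zhang bound for the elliptic paraboloid in $\R^D$.

Theorem \ref{main} rests on a new multilinear estimate. For $\omega_1,\dots,\omega_k\in\R^n$ put
\[
\Delta(\omega_1,\dots,\omega_k)=\det\big(M(\omega_j-\omega_1)\cdot(\omega_l-\omega_1)\big)_{2\le j,l\le k}.
\]
Thus $\Delta\ne0$ means that the points are affinely independent and that $Q$ is nondegenerate on the span of their differences.

\begin{theorem}\label{multi}
Let $2\le k\le d$ and $k\le s<\infty$. Let $U_1,\dots,U_k\subset\R^n$ be compact sets with $\Delta\neq0$ on $U_1\times\dots\times U_k$. For all $\eps>0$, $R\ge1$, $w\ge0$ and $f_i$ supported in $U_i$,
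\begin{equation}\label{multieq}
\int_{\R^n\times[-R,R]}w\prod_{i=1}^k|Ef_i|^{2/k}\le CR^\eps[w]_{s,R}\prod_{i=1}^k\|f_i\|_2^{2/k},
\end{equation}
where $C$ is independent of $R$, $w$ and the $f_i$, and
\[
[w]_{s,R}=\sup_{z\in\R^d,\ 1\le r\le R}r^{1-\frac{d+k}{2s}}\|w\|_{L^s(B(z,r))}.
\]
\end{theorem}

We need only $s=k$. The choice $s=\frac{d+k}2$ gives, by duality,
\begin{equation}\label{klinear}
\Big\|\prod_{i=1}^k|Ef_i|^{1/k}\Big\|_{L^{\frac{2(d+k)}{d+k-2}}(B(0,R))}\le CR^\eps\prod_{i=1}^k\|f_i\|_2^{1/k}.
\end{equation}
For $m=0$ the condition $\Delta\ne0$ is just transversality, so \eqref{klinear} is the $k$-linear restriction conjecture for the paraboloid, with an $R^\eps$ loss; see \cite{Ben} and \cite[Conjecture 1.4]{G2}. Estimate \eqref{klinear} was proved for $k=2$ in \cite{Tao,Lee,Var}, for $k=d$ in \cite{BCT}, for $k=d-1$ in \cite{Bej}, and for $k=d-2$ in the recent preprint \cite{Tem}. Guth \cite{G2} proved a weaker $k$-broad version for $m=0$. The preprint \cite{Tac} takes a different approach to the unweighted problem for general $k$. None of these results is used here.

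\subsection{Method}
We write points in base $K$ and measure functions by applying a mixed Lebesgue norm to each digit in turn. An oscillatory integral operator is bounded in such norms as soon as a single finite Fourier matrix is (Lemma \ref{butterfly}). The proof combines the butterfly factorization from numerical analysis \cite{CDY} with tensorization by Minkowski's inequality, as in Beckner \cite{Bec}. We apply this to $E$ and to the off-diagonal part of $EE^*$. The resulting \emph{linear} estimates are multiplied together using the Loomis--Whitney inequality at each scale, in the spirit of \cite{G1}.

The induction on scales follows Wolff \cite{Wol}, Tao \cite{Tao} and, for weights, Erdo\u{g}an \cite{Er}, with their wave packet combinatorics replaced by a greedy algorithm. Theorem \ref{main} then follows from the broad--narrow scheme of \cite{BG,DZ,BEH}. Here narrowness is measured by the \emph{rank} of $Q$ on a subspace instead of its dimension. The only deep result used to prove \eqref{fractal} is the Bourgain--Demeter decoupling theorem for the elliptic paraboloid.

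\section{Three lemmas}

Fix an integer $K\ge4$ and let $[K]=\{0,\dots,K-1\}$. A \emph{mixed norm} on functions on $[K]^N$ is obtained by taking $\ell^p$ norms in the $N$ coordinates one after another, in some order and with possibly different exponents. It is \emph{lower} if all exponents lie in $[1,2]$, and \emph{upper} if all lie in $[2,\infty]$. Mixed norms are monotone in the absolute value of the function and lie between the $\ell^\infty$ and $\ell^1$ norms. The dual $Y^*$ of an upper norm $Y$ is the lower norm with the conjugate exponents in the same order.

A cube $A=c_A+[0,\ell_A)^N$ has children $A_a$, $a\in[K]^N$, with corner $c_A+\ell_Aa/K$ and side $\ell_A/K$. The set $\mathcal D_J(P)$ of $J$th generation descendants of a cube $P$ is indexed by strings $(a^1,\dots,a^J)$ of digits $a^j\in[K]^N$, with $a^1$ the coarsest. For a mixed norm $Y$, let $Y^J$ be the norm on functions on $\mathcal D_J(P)$ that applies $Y$ first in $a^J$, then in $a^{J-1}$, and so on. For a bounded continuous function $u$ and a finite complex measure $\psi$ on $P$, set
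\[
\|u\|_{Y^J(P)}=\big\|(\sup\nolimits_A|u|)_{A\in\mathcal D_J(P)}\big\|_{Y^J},\qquad
\|\psi\|_{Z^J(P)}=\big\|(|\psi|(A))_{A\in\mathcal D_J(P)}\big\|_{Z^J}.
\]
By finite-dimensional duality, using one point mass in each $A$,
\begin{equation}\label{dual}
\|u\|_{Y^J(P)}=\sup\Big\{\Big|\int u\,d\bar\psi\Big|:\ \|\psi\|_{(Y^*)^J(P)}\le1\Big\}.
\end{equation}

\begin{lemma}\label{butterfly}
Let $Y$ be an upper norm on $[K]^N$, $Z$ a lower norm on $[K]^{N'}$, and $H$ a real $N\times N'$ matrix. Let $\mathfrak M$ be the $Z\to Y$ operator norm of the matrix $(e^{ia\cdot Hb/K})_{a\in[K]^N,\,b\in[K]^{N'}}$. Let $\phi(z,y)$ be smooth on $\{z\in\C^N:|z|_\infty<6\}\times[0,1]^{N'}$, holomorphic in $z$, and real for real $z$. Suppose that
\[
|\partial_{z_j}\partial_{y_l}\phi-H_{jl}|\le\eta:=K^{-N-N'-1}\quad\text{for all }j,l .
\]
Then for every $J\ge0$ the function $u(z)=\int e^{iK^J\phi(z,y)}\,d\psi(y)$ satisfies
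\[
\|u\|_{Y^J([0,1)^N)}\le C^{J+1}\mathfrak M^J\|\psi\|_{Z^J([0,1)^{N'})}.
\]
The constant $C$ depends only on $N$, $N'$ and an upper bound for $\|H\|$. In particular, it does not depend on $K$.
\end{lemma}

\begin{proof}
Write $\mathcal D_j$ and $\mathcal D'_j$ for the descendants of the two unit cubes. Integrating the mixed derivative gives
\begin{equation}\label{rect}
\phi(z,y)-\phi(z,y')=\phi(z',y)-\phi(z',y')+(z-z')\cdot H(y-y')+O(\eta|z-z'||y-y'|).
\end{equation}
Let $A^*=\{z\in\C^N:|z-c_A|_\infty\le4\ell_A\}$. For $A\in\mathcal D_j$ and $B\in\mathcal D'_{J-j}$ define
\[
v_B(z)=\int_Be^{iK^J(\phi(z,y)-\phi(z,c_B))}\,d\psi(y),\qquad n_j(A,B)=\sup_{A^*}|v_B|,
\]
and put
\[
\mathcal N_j=\Big\|\,\|n_j(A,B)\|_{Z^{J-j}_B}\Big\|_{Y^j_A},
\]
where a subscript indicates the variable in which a norm is taken. For $B\in\mathcal D'_J$, \eqref{rect} with $z'=0$ shows that the phase in $v_B$ has imaginary part $O(1)$. Hence $\mathcal N_0\le C\|\psi\|_{Z^J}$. For $B=[0,1)^{N'}$ and real $z$ we have $|v_B(z)|=|u(z)|$. Hence $\|u\|_{Y^J}\le\mathcal N_J$. It remains to show that $\mathcal N_{j+1}\le C\mathfrak M\mathcal N_j$.

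Fix $A\in\mathcal D_j$ and $B\in\mathcal D'_{J-j-1}$, so that $K^J\ell_A\ell_B=K$. We claim that
\begin{equation}\label{step}
\|n_{j+1}(A_a,B)\|_{Y_a}\le C\mathfrak M\,\|n_j(A,B_b)\|_{Z_b}.
\end{equation}
A point of $A_a^*$ has the form $z=c_A+\ell_A(a+\zeta)/K$ with $|\zeta|_\infty\le4$. Note that $|(a+\zeta)/K|_\infty\le2$, so $z\in A^*$. By \eqref{rect} with $z'=c_A$,
\[
K^J\big(\phi(z,c_{B_b})-\phi(z,c_B)\big)=\vartheta_b+(a+\zeta)\cdot Hb/K+O(K\eta),
\]
where $\vartheta_b$ is real and independent of $a$ and $\zeta$. Splitting $B$ into its children, we get
\[
v_B(z)=\sum_be^{ia\cdot Hb/K}\,G_b\Big(\frac{a+\zeta}K,\zeta\Big)+O\Big(K\eta\sum_bn_j(A,B_b)\Big),
\]
where
\[
G_b(\upsilon,\zeta)=e^{i\vartheta_b}e^{i\zeta\cdot Hb/K}v_{B_b}(c_A+\ell_A\upsilon).
\]
On the polydisc $|\upsilon|_\infty\le4$, $|\zeta|_\infty\le8$, the function $G_b$ is holomorphic and bounded by $Cn_j(A,B_b)$. By Cauchy's estimates,
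\[
G_b(\upsilon,\zeta)=\sum_{\gamma,\gamma'}g_{b,\gamma,\gamma'}(\upsilon/4)^\gamma(\zeta/8)^{\gamma'},\qquad |g_{b,\gamma,\gamma'}|\le Cn_j(A,B_b).
\]
The coefficients do not depend on $a$. Therefore
\[
n_{j+1}(A_a,B)\le\sum_{\gamma,\gamma'}2^{-|\gamma|-|\gamma'|}\Big|\sum_be^{ia\cdot Hb/K}g_{b,\gamma,\gamma'}\Big|+CK\eta\sum_bn_j(A,B_b).
\]
Take the $Y$ norm in $a$. The first term contributes at most $C\mathfrak M\|n_j(A,B_b)\|_{Z_b}$, and the second at most $CK^{1+N+N'}\eta\|n_j(A,B_b)\|_{Z_b}$. Since $\mathfrak M\ge1$, this proves \eqref{step}.

Every exponent of $Y$ is at least every exponent of $Z$. So repeated use of Minkowski's inequality, followed by \eqref{step}, gives for each $A$
\begin{align*}
\Big\|\,\|n_{j+1}(A_a,B)\|_{Z^{J-j-1}_B}\Big\|_{Y_a}
&\le\Big\|\,\|n_{j+1}(A_a,B)\|_{Y_a}\Big\|_{Z^{J-j-1}_B}\\
&\le C\mathfrak M\,\|n_j(A,\cdot)\|_{Z^{J-j}} .
\end{align*}
Taking the $Y^j$ norm in $A$ gives $\mathcal N_{j+1}\le C\mathfrak M\mathcal N_j$.
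\end{proof}

The next lemma is a form of the large sieve inequality.

\begin{lemma}\label{sieve}
Let $G$ be an invertible real $\ell\times\ell$ matrix. The matrix $(e^{ia\cdot Gb/K})_{a,b\in[K]^\ell}$ has $\ell^2$ operator norm at most $CK^{\ell/2}$, where $C$ depends only on $\ell$ and upper bounds for $\|G\|$ and $\|G^{-1}\|$.
\end{lemma}

\begin{proof}
Take a Schwartz function $\varphi\ge1_{[0,1]^\ell}$ with $\widehat\varphi$ compactly supported. By Poisson summation,
\[
\sum_{a\in\mathbb Z^\ell}\varphi(a/K)\Big|\sum_bc_be^{ia\cdot Gb/K}\Big|^2
=K^\ell\sum_{b,b'}c_b\overline{c_{b'}}\sum_{\nu\in\mathbb Z^\ell}\widehat\varphi\big(2\pi K\nu-G(b-b')\big).
\]
Only $O(1)$ values of $\nu$ contribute, and for each of them only $O(1)$ values of $b-b'$ contribute. So the right side is $O(K^\ell\sum|c_b|^2)$.
\end{proof}

The third lemma replaces the decomposition into related and unrelated wave packets in \cite{Wol,Tao}. Its proof uses matching pursuit \cite{MZ}.

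\begin{lemma}\label{greedy}
Let $\mathcal B$ be a finite set with a symmetric, reflexive relation $\sim$ in which each element is related to at most $n_0$ elements. Let $\mathcal G_B$, $B\in\mathcal B$, be bounded subsets of a Hilbert space, and let $\lambda>0$. Suppose that $|(g,g')|\le\lambda^2$ whenever $g\in\mathcal G_B$, $g'\in\mathcal G_{B'}$ and $B\not\sim B'$. Then for every unit vector $f$ there are vectors $f_B$ with
\[
\sum_B\|f_B\|^2\le5n_0,\qquad \|f-f_B\|\le1,\qquad \sup_{g\in\mathcal G_B}|(f-f_B,g)|\le|\mathcal B|\lambda .
\]
\end{lemma}

\begin{proof}
Fix $B$ and put $r_0=f$. As long as some $g_l\in\mathcal G_B$ has $|(r_l,g_l)|>|\mathcal B|\lambda$, set $c_l=(r_l,g_l)/\|g_l\|^2$ and $r_{l+1}=r_l-c_lg_l$. Then
\[
\|r_l\|^2-\|r_{l+1}\|^2=\frac{|(r_l,g_l)|^2}{\|g_l\|^2}\ge|\mathcal B|\lambda|c_l| .
\]
The decrements are bounded below because $\mathcal G_B$ is bounded, so the process stops. The vector $f_B=\sum_lc_lg_l$ has the second and third properties, and $\sum_l|c_l|\le(|\mathcal B|\lambda)^{-1}$.

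It follows that $|(f_B,f_{B'})|\le|\mathcal B|^{-2}$ for $B\not\sim B'$. Also, $\|f-f_B\|\le1$ gives $\|f_B\|^2\le2\operatorname{Re}(f,f_B)$. Hence $\Sigma=\sum_B\|f_B\|^2$ satisfies
\[
\Sigma\le2\Big\|\sum_Bf_B\Big\|\le2(n_0\Sigma+1)^{1/2},
\]
which forces $\Sigma\le4n_0+1\le 5n_0$.
\end{proof}

\section{Proof of Theorem \ref{multi}}

\subsection{Set-up}
Fix $\eps>0$ and a tuple $\omega=(\omega_1,\dots,\omega_k)$ with $\Delta(\omega)\ne0$. We first treat functions supported near these points.

The vectors $\mathbf v_i=(-2M\omega_i,1)$, $1\le i\le k$, are linearly independent. Complete them to a basis $\mathbf v_1,\dots,\mathbf v_d$ of $\R^d$, and introduce coordinates $z$ by $(x(z),t(z))=\sum_jz_j\mathbf v_j$. For $i\le k$ let
\[
\pi_iz=x(z)+2t(z)M\omega_i .
\]
The map $\pi_i:\R^d\to\R^n$ is onto, with kernel $\R e_i$, and $\pi_ie_j=2M(\omega_i-\omega_j)$ for $j\le k$. The vectors $\omega_j-\omega_i$, $j\ne i$, form a basis of the span of all the differences, on which $Q$ is nondegenerate. Hence
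\begin{equation}\label{gram}
(M\pi_ie_j\cdot\pi_ie_l)_{j,l\in\{1,\dots,k\}\setminus\{i\}}\quad\text{is invertible.}
\end{equation}

Fix an integer $K_0$ with $K_0^\eps\ge10\cdot3^d$. The integer $K$ will be chosen large in terms of the data fixed so far. Implicit constants in this section may depend on those data, including $K_0$. They depend on $K$ only when this is indicated by a subscript, and they never depend on $R$.

Choose a smooth function $0\le\chi_i\le1$ that is supported in $B(\omega_i,K^{-2d-3})$ and equals $1$ near $\omega_i$. For $f\in L^2(\R^n)$ and a finite complex measure $\psi$, let
\[
T_if(z)=E(\chi_if)(x(z),t(z)),\qquad
T_i^*\psi(\xi)=\chi_i(\xi)\int e^{-i(x(z)\cdot\xi+t(z)Q(\xi))}\,d\psi(z).
\]
Thus $(f,T_i^*\psi)=\int T_if\,d\bar\psi$.

For $a\in[K]^d$ write $a^{(i)}=(a_j)_{j\le k,\,j\ne i}$ and $a''=(a_j)_{j>k}$. Define two upper norms:
\[
\|F\|_{X_i}=\Big(\sum_{a''}\sum_{a^{(i)}}\max_{a_i}|F(a)|^2\Big)^{1/2},\qquad
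\|F\|_{Y_i}=\max_{a''}\Big(\sum_{a^{(i)}}\max_{a_i}|F(a)|^2\Big)^{1/2}.
\]
For fixed $a''$, the Loomis--Whitney inequality gives
\[
\sum_{a_1,\dots,a_k}\prod_{i=1}^k|F_i(a)|^{\frac2{k-1}}\le\prod_{i=1}^k\Big(\sum_{a^{(i)}}\max_{a_i}|F_i(a)|^2\Big)^{\frac1{k-1}}.
\]
Sum in $a''$, bounding one factor by its maximum and applying H\"older's inequality to the other $k-1$. For any index $i_0$ this yields
\[
\Big\|\prod_iF_i\Big\|_{\ell^{2/(k-1)}}\le\|F_{i_0}\|_{Y_{i_0}}\prod_{i\ne i_0}\|F_i\|_{X_i}.
\]
Apply this to each digit in turn, starting with the finest. If $P$ has side $K^Jh$, we obtain
\begin{equation}\label{LW}
\Big\|\prod_iu_i\Big\|_{L^{2/(k-1)}(P)}\le h^{\frac{d(k-1)}2}\|u_{i_0}\|_{Y_{i_0}^J(P)}\prod_{i\ne i_0}\|u_i\|_{X_i^J(P)}.
\end{equation}

\subsection{Two linear estimates}
For $R\ge K^{4d+4}$, define an integer $J\ge0$ and a number $h$ by
\[
R=K^Jh^2,\qquad K^{2d+2}\le h<K^{2d+5/2}.
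\]

\begin{proposition}\label{linear}
There is $C_0\ge1$, independent of $K$ and $R$, such that the following holds for all sufficiently large $K$. Let $P,P'$ be cubes of side $K^Jh=R/h$.
\begin{enumerate}
\item[(a)] $\|T_if\|_{X_i^J(P)}\lesssim C_0^J\|f\|_2$.
\item[(b)] If $R/(2K_0)\le|c_P-c_{P'}|_\infty\le2R$ and $\psi$ is a measure on $P'$, then
\[
\|T_iT_i^*\psi\|_{Y_i^J(P)}\lesssim_KC_0^JR^{-\frac{d-k}2}\|\psi\|_{(Y_i^*)^J(P')}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
When $K$ is large, any quantity that is $O(1/h)$ is smaller than $K^{-2d-1}$. It is therefore an admissible error in Lemma \ref{butterfly}.

(a) The support of $\chi_i$ lies in the cube $\xi_0+[0,1/h)^n$ centred at $\omega_i$. Substitute $z=c_P+(R/h)\tilde z$ and $\xi=\xi_0+y/h$. The phase $x(z)\cdot\xi+t(z)Q(\xi)$ becomes $K^J\phi(\tilde z,y)$, where $\phi$ is a real polynomial with
\[
\partial_{\tilde z_j}\nabla_y\phi=x(e_j)+2t(e_j)M\xi=\pi_ie_j+O(1/h).
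\]
Apply Lemma \ref{butterfly} with $a\cdot Hb=\pi_ia\cdot b$, $Z=\ell^2$ and $Y=X_i$. The form $\pi_ia\cdot b$ does not involve $a_i$, and it is nondegenerate in the remaining variables. So $\mathfrak M\lesssim K^{n/2}$ by Lemma \ref{sieve}. Let $\psi$ be the image of $\chi_if\,d\xi$ under $\xi\mapsto y$. By Cauchy--Schwarz, $\|\psi\|_{Z^J}\le(K^Jh)^{-n/2}\|f\|_2$. This proves (a).

(b) We have
\[
T_iT_i^*\psi(z)=\int\mathcal K(z-z')\,d\psi(z'),\qquad \mathcal K(z)=E(\chi_i^2)(x(z),t(z)).
\]
Since $\|1\|_{Y_i^J(P)}\le R^d$ and $|\psi|(P')\le R^d\|\psi\|_{(Y_i^*)^J(P')}$, we may discard any part of $\mathcal K$ that is $O_K(R^{-3d})$ on $P-P'$.

Put $z_0=c_P-c_{P'}$ and $t_0=t(z_0)$. For $z\in P-P'$ and $\xi\in\operatorname{supp}\chi_i$, the $\xi$-gradient of the phase defining $\mathcal K$ is $\pi_iz_0+O(R/h)$. If $|\pi_iz_0|\ge C_1R/h$, for a suitable $C_1$ independent of $K$, then integration by parts shows that all of $\mathcal K$ may be discarded. So assume that $|\pi_iz_0|\le C_1R/h$. The map $z\mapsto(\pi_iz,t(z))$ is invertible and $|z_0|\approx R$. Hence $|t_0|\approx R$ when $K$ is large.

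Write $\chi_i^2(\xi)=\int\kappa(y)e^{iy\cdot\xi}\,dy$ with $\kappa$ Schwartz. The formula for the Schr\"odinger kernel gives, on $P-P'$,
\[
\mathcal K(z)=c\,|t(z)|^{-n/2}\int\kappa(y)e^{i\Phi_y(z)}\,dy,\qquad
\Phi_y(z)=-\frac{Q(x(z)+y)}{4t(z)},
\]
where $c$ is a constant with $|c|=\pi^{n/2}$. The part with $|y|>R/h$ may be discarded. For $z\in P$ and $z'\in P'$,
\[
|t(z-z')|^{-n/2}=|t_0|^{-n/2}\Big(1+\frac{t(z-c_P)}{t_0}-\frac{t(z'-c_{P'})}{t_0}\Big)^{-n/2}.
\]
Both fractions are $O(1/h)$. Expanding in a double power series, we write the last factor as a sum of products $p(z)q(z')$ with $\sum\|p\|_\infty\|q\|_\infty\lesssim1$. Our norms are monotone, $\|\kappa\|_1\lesssim_K1$, and $R^{-n/2}K^{J(k-1)/2}\le R^{-(d-k)/2}$. So it suffices to prove, for each fixed $|y|\le R/h$, that
\begin{equation}\label{pure}
\Big\|\int e^{i\Phi_y(\cdot-z')}\,d\psi(z')\Big\|_{Y_i^J(P)}\lesssim C_0^JK^{J(k-1)/2}\|\psi\|_{(Y_i^*)^J(P')}.
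\end{equation}

Since $x(z)=\pi_iz-2t(z)M\omega_i$, the function $\Phi_y$ differs from $-Q(\pi_iz+y)/(4t(z))$ by an affine function of $z$. For complex $z=z_0+O(R/h)$ we have $\pi_iz+y=O(R/h)$ and $t(z)=t_0+O(R/h)$. So $\Phi_y$ is holomorphic there, and
\[
\partial_j\partial_l\Phi_y(z)=-\frac{M\pi_ie_j\cdot\pi_ie_l}{2t_0}+O\Big(\frac1{hR}\Big).
\]
Rescale $P$ and $P'$ to unit cubes, and define $\phi$ by $K^J\phi(\tilde z,\tilde z')=\Phi_y(z_0+(R/h)(\tilde z-\tilde z'))$. Because $(R/h)^2=K^JR$, this $\phi$ satisfies the hypotheses of Lemma \ref{butterfly} with
\[
a\cdot Hb=\frac R{2t_0}\,M\pi_ia\cdot\pi_ib,\qquad \frac{R}{|t_0|}\approx1 .
\]

The matrix $(e^{ia\cdot Hb/K})$ does not depend on $a_i$ or $b_i$. For fixed $a''$ and $b''$, it equals $(e^{ia^{(i)}\cdot Gb^{(i)}/K})$ up to unimodular row and column factors, where $G$ is $R/(2t_0)$ times the matrix in \eqref{gram}. By the triangle inequality in $b''$ and Lemma \ref{sieve},
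\[
\Big\|\sum_be^{ia\cdot Hb/K}F(b)\Big\|_{Y_i}\lesssim K^{\frac{k-1}2}\sum_{b''}\Big(\sum_{b^{(i)}}\Big(\sum_{b_i}|F(b)|\Big)^2\Big)^{1/2}=K^{\frac{k-1}2}\|F\|_{Y_i^*}.
\]
Lemma \ref{butterfly}, with $Y=Y_i$ and $Z=Y_i^*$, now gives \eqref{pure}.
\end{proof}

\subsection{Induction on scales}
Fix $K\ge4K_0$ so large that Proposition \ref{linear} holds and $C_0^2\le K^\eps$. Then $C_0^{2J}\le R^\eps$. Let $\mathcal A(R)$ be the least constant such that
\[
\int_{\mathbf Q}w\prod_i|T_if_i|^{2/k}\,dz\le\mathcal A(R)[w]_{s,R}\prod_i\|f_i\|_2^{2/k}
\]
for all cubes $\mathbf Q$ of side $R$, all $w\ge0$, and all $f_i\in L^2(\R^n)$. Clearly $\mathcal A(R)\lesssim_K1$ for $1\le R\le K^{4d+4}$. Let $R\ge K^{4d+4}$, and normalize $\|f_i\|_2=[w]_{s,R}=1$.

Divide $\mathbf Q$ into $K_0^d$ cubes $B$ of side $R/K_0$. Write $B\sim B'$ if their closures meet. Cover each $B$ by a family $\mathcal P_B$ of $O_K(1)$ cubes of side $R/h$ that meet $B$. For each $i$, apply Lemma \ref{greedy} to $f_i$ and the sets
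\[
\mathcal G_B=\{T_i^*\psi:\ \psi\text{ a measure on some }P\in\mathcal P_B,\ \|\psi\|_{(Y_i^*)^J(P)}\le1\}.
\]
By Proposition \ref{linear}(b) and \eqref{dual}, we may take $\lambda^2\approx_KC_0^JR^{-(d-k)/2}$. Using \eqref{dual} again, we obtain decompositions $f_i=f_{i,B}+g_{i,B}$ with $\|g_{i,B}\|_2\le1$ and
\begin{equation}\label{decomp}
\sum_B\|f_{i,B}\|_2^2\le5\cdot3^d,\qquad
\|T_ig_{i,B}\|_{Y_i^J(P)}\lesssim_KC_0^JR^{-\frac{d-k}4}\quad(P\in\mathcal P_B).
\end{equation}

Since $2/k\le1$, on $B$ we can use the bound
\[
\prod_i|T_if_i|^{2/k}\le\prod_i\big(|T_if_{i,B}|^{2/k}+|T_ig_{i,B}|^{2/k}\big)
\]
and expand the product. By H\"older's inequality and \eqref{decomp}, the terms containing no $g_{i,B}$ contribute at most
\[
\mathcal A(R/K_0)\sum_B\prod_i\|f_{i,B}\|_2^{2/k}\le5\cdot3^d\,\mathcal A(R/K_0).
\]
Every other term has the form $F=\prod_i|u_i|^{2/k}$. Here each $u_i$ is the image under $T_i$ of a function of norm at most $2$, and $u_{i_0}=T_{i_0}g_{i_0,B}$ for some $i_0$. By \eqref{LW}, \eqref{decomp} and Proposition \ref{linear}(a),
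\[
\|F\|_{L^{k/(k-1)}(B)}\lesssim_KC_0^{2J}R^{-\frac{d-k}{2k}}\le R^{\eps-\frac{d-k}{2k}}.
\]
Plancherel's theorem on each time slice gives $\|F\|_{L^1(B)}\le\prod_i\|u_i\|_{L^2(B)}^{2/k}\lesssim R$. Combining these two bounds by H\"older's inequality, with weights $k/s$ and $1-k/s$, we get
\[
\|F\|_{L^{s/(s-1)}(B)}\lesssim_KR^{\eps+1-\frac{d+k}{2s}},\qquad\text{and so}\qquad\int_BwF\lesssim_KR^\eps .
\]
Thus $\mathcal A(R)\le5\cdot3^d\mathcal A(R/K_0)+C_KR^\eps$. Since $K_0^\eps\ge10\cdot3^d$, induction gives $\mathcal A(R)\lesssim_KR^\eps$.

\subsection{Completion of the proof}
Return to the coordinates $(x,t)$; this changes $[w]_{s,R}$ by a bounded factor. We have shown that every $\omega$ with $\Delta(\omega)\ne0$ has a product neighbourhood for which \eqref{multieq} holds, provided the integral is restricted to any one ball of radius $O(R)$. Cover $\prod_iU_i$ by finitely many such neighbourhoods. Then split each $U_i$ into finitely many pieces, so small that every product of pieces lies in one of the neighbourhoods. Summing over the pieces proves \eqref{multieq} on balls of radius $O(R)$, for all admissible $U_i$.

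It remains to pass to the slab. Take $\rho_i\in C_c^\infty$ equal to $1$ on $U_i$, with $\Delta\ne0$ on $\prod_i\operatorname{supp}\rho_i$. Write $f_i=\widehat{g_i}$, so that $Ef_i(x,t)=\int E\rho_i(x-y,t)g_i(y)\,dy$. For $|t|\le R$ and $|x-y|\ge CR$, the kernel is $O_N(|x-y|^{-N})$ for every $N$. Tile $\R^n$ by cubes $I$ of side $R$. With $C'$ a large constant, set
\[
f_{i,I}=\rho_i\,\widehat{g_i1_{C'I}},\qquad
a_{i,I}^2=\int|g_i(y)|^2\big(1+\operatorname{dist}(y,I)/R\big)^{-d}\,dy .
\]
Then $\sum_Ia_{i,I}^2\lesssim\|f_i\|_2^2$ and $\|f_{i,I}\|_2+\|Ef_{i,I}\|_\infty\lesssim a_{i,I}$. On $I\times[-R,R]$ we have $Ef_i=Ef_{i,I}+O_N(R^{-N}a_{i,I})$, and the integral of $w$ over this set is $O(R^d[w]_{s,R})$. So this set contributes $O(R^\eps[w]_{s,R}\prod_ia_{i,I}^{2/k})$ to \eqref{multieq}. Summing in $I$ by H\"older's inequality proves Theorem \ref{multi}. \qed

\section{Proof of Theorem \ref{main}}

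Fix $0<\eps<1$, let $S$ be as in \eqref{S}, and put
\[
p=\frac{2D}{D-2}\le6,\qquad\text{so that}\qquad\frac2p+\frac2D=1 .
\]
In this section $K$ is a new large integer, to be chosen in terms of $\eps$ and $d$. Again, constants depend on $K$ only when this is indicated. Points of $\R^d$ are written $z=(x,t)$, and all functions to which $E$ is applied are supported in $[-1,1]^n$. Define
\[
W(y)=(1+|y|)^{-10d^2},\qquad \av u(z)=\Big(\int|u(z+y)|^p\,W(y/K^2)\,dy\Big)^{1/p}.
\]

We record three standard facts for $u=Ef$. First, $\av u(z)\approx\av u(z')$ if $|z-z'|\le1$. Second, $u=u*\varphi$ for a fixed Schwartz function $\varphi$, so $|u|\lesssim\av u$. Third,
\begin{equation}\label{LC}
\av u(z)^a\lesssim_K\int|u(z+y)|^a(1+|y|)^{-d-1}\,dy,\qquad 2/d\le a\le1 .
\end{equation}
To prove \eqref{LC}, let $\Gamma=\sup_y|u(z+y)|(1+|y|)^{-(d+1)/a}$, which is finite. Then $\av u(z)\lesssim_K\Gamma$, because $p(d+1)/a<10d^2-d$. The identity $u=u*\varphi$ gives
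\[
\Gamma\lesssim\int|u(z+y)|(1+|y|)^{-\frac{d+1}a}\,dy\le\Gamma^{1-a}\int|u(z+y)|^a(1+|y|)^{-d-1}\,dy,
\]
and \eqref{LC} follows.

\subsection{Decoupling near subspaces of low rank}
Call an affine subspace $V\subset\R^n$ \emph{narrow} if $Q$ has rank at most $D-2$ on the linear subspace $V-V$. Divide $[-1,1]^n$ into cubes $\tau$ of side $2/K$, and write $g_\tau=g1_\tau$.

\begin{lemma}\label{dec}
If $g$ is supported in the $K^{-1}$-neighbourhood of a narrow subspace $V$, then for every $z$,
\[
\av{Eg}(z)\le\mathfrak D\Big(\sum_\tau\av{Eg_\tau}(z)^2\Big)^{1/2},\qquad \mathfrak D=C_\eps K^{\frac mD+\frac\eps2},
\]
where $C_\eps\ge1$ is independent of $V$ and $K$.
\end{lemma}

\begin{proof}
We use the Bourgain--Demeter theorem \cite{BD} in the following standard form. Let $\ell\ge1$ and $2\le p\le2(\ell+2)/\ell$. Let $\eta_\nu\in\R^\ell$ be points of size $O(1)$, with $O(1)$ of them in any ball of radius $K^{-1}$. Suppose that $F_\nu\in L^p(\R^{\ell+1})$ has Fourier support in
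\[
\{(\eta,\rho):\ |\eta-\eta_\nu|\lesssim K^{-1},\ |\rho-|\eta|^2|\lesssim K^{-2}\}.
\]
Then $\|\sum_\nu F_\nu\|_p\lesssim_\eps K^{\eps/2}(\sum_\nu\|F_\nu\|_p^2)^{1/2}$.

Convolve $W^{1/p}$ with a nonzero, nonnegative Schwartz function whose Fourier support lies in the unit ball. This gives $\Phi\approx W^{1/p}$ with Fourier support in the unit ball. Put $F_\tau=\Phi((\cdot-z)/K^2)Eg_\tau$. Its Fourier support lies within $K^{-2}$ of the graph of $Q$ over $\tau$. It suffices to decouple the $F_\tau$ in $L^p(\R^d)$.

Let $V_+=(V-V)\cap\ker(M-I)$. This space has codimension at most $m$ in $V-V$. The form $Q$ is positive definite on $V_+$, so narrowness gives $\ell:=\dim V_+\le D-2$. Write $\xi=\eta+\zeta$ with $\eta\in V_+$ and $\zeta\in V_+^\perp$. Since $M\eta=\eta$,
\[
Q(\xi)=|\eta|^2+Q(\zeta).
\]

Tile $V_+^\perp$ by cubes $\kappa$ of side $K^{-1}$. Group the $\tau$ with $g_\tau\ne0$ according to the cube $\kappa$ containing the $\zeta$-component of their centre, and let $F_\kappa$ be the sum of the $F_\tau$ in a group. The projection of $V$ to $V_+^\perp$ has dimension at most $m$, so there are $O(K^m)$ groups. The function $F_\kappa$ has $\zeta$-frequencies in a fixed dilate of $\kappa$. Insert smooth cutoffs to these dilates, and interpolate between Plancherel's theorem in $L^2$ and Cauchy--Schwarz in $L^\infty$. This gives the flat decoupling inequality
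\[
\Big\|\sum_\kappa F_\kappa\Big\|_p\lesssim K^{m(\frac12-\frac1p)}\Big(\sum_\kappa\|F_\kappa\|_p^2\Big)^{1/2},\qquad \frac12-\frac1p=\frac1D .
\]

Within one group, $Q(\zeta)$ equals an affine function up to $O(K^{-2})$. A shear and a modulation remove this affine function. Now freeze the variables dual to $\zeta$ and apply the Bourgain--Demeter theorem in the remaining $\ell+1$ variables. This is allowed because $\ell\le D-2$ implies $p\le2(\ell+2)/\ell$. (If $\ell=0$, the group has $O(1)$ members and the triangle inequality suffices.) Integrating in the frozen variables and using Minkowski's inequality gives $\|F_\kappa\|_p^2\lesssim_\eps K^{\eps}\sum_\tau\|F_\tau\|_p^2$, with the sum taken over the group. The lemma follows.
\end{proof}

\subsection{The broad--narrow inequality}
For a multiple $K'$ of $K$, divide $[-1,1]^n$ into closed cubes $\theta$ of side $2/K'$. Call a tuple $(\theta_1,\dots,\theta_k)$ \emph{broad} if $D\le k\le d$ and $\Delta\ne0$ on $\theta_1\times\dots\times\theta_k$.

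\begin{lemma}\label{dich}
For each $K$ there is a $K'$ with the following property. Every family of cubes $\theta$ either contains a broad tuple or lies in the $K^{-1}$-neighbourhood of a narrow subspace.
\end{lemma}

\begin{proof}
Suppose not. Then for a sequence $K'\to\infty$ there are nonempty families with neither property. After passing to a subsequence, their unions converge in the Hausdorff metric to a compact set $\Omega$. For $D\le k\le d$, the function $\Delta$ vanishes on $\Omega^k$. Otherwise, by continuity, the families would eventually contain broad tuples.

Choose an affine basis $\omega_1,\dots,\omega_{r+1}\in\Omega$ of the affine hull $V$ of $\Omega$. All principal minors of order at least $D-1$ of the matrix $(M(\omega_j-\omega_1)\cdot(\omega_l-\omega_1))_{j,l\ge2}$ vanish. A nonzero real symmetric matrix has a nonzero principal minor whose order equals its rank. Hence $V$ is narrow. But the families eventually lie in the $K^{-1}$-neighbourhood of $V$, a contradiction.
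\end{proof}

Fix this $K'$. We claim that, pointwise,
\begin{equation}\label{BN}
\av{Ef}^2\le4\mathfrak D^2\sum_\tau\av{Ef_\tau}^2+C_K\sum_{(\theta_1,\dots,\theta_k)\text{ broad}}\ \prod_{i=1}^k\av{Ef_{\theta_i}}^{2/k}.
\end{equation}
Fix a point $z$, at which all quantities are now evaluated. Let $\gamma=(4\mathfrak D(K')^n)^{-1}$, and consider the family of $\theta$ with $\av{Ef_\theta}\ge\gamma\av{Ef}$. If it contains a broad tuple, then \eqref{BN} holds with $C_K=\gamma^{-2}$. Otherwise, by Lemma \ref{dich}, we may apply Lemma \ref{dec} to the sum $g$ of the $f_\theta$ in this family. The remaining $\theta$ satisfy $\sum_\theta\av{Ef_\theta}\le\av{Ef}/(4\mathfrak D)$. Therefore
\[
\av{Ef}\le\mathfrak D\Big(\sum_\tau\av{Eg_\tau}^2\Big)^{1/2}+\tfrac14\av{Ef}
\le\mathfrak D\Big(\sum_\tau\av{Ef_\tau}^2\Big)^{1/2}+\tfrac12\av{Ef},
\]
which again gives \eqref{BN}.

\subsection{The induction}
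For $w\ge0$ put
\[
\{w\}=\sup_{z,\ r\ge K^2}\Big(r^{-\alpha}\int_{B(z,r)}w^{D/2}\Big)^{2/D}.
\]
For $R\ge1$, let $\mathcal C(R)$ be the least constant such that
\[
\int w\,\av{Ef}^2\le\mathcal C(R)\{w\}\|f\|_2^2
\]
for all $f$ and all $w$ supported in $\{|t|\le R\}$. We will show that $\mathcal C(R)\lesssim_KR^{S+\eps}$. Normalize $\{w\}=\|f\|_2=1$.

\emph{A preliminary bound.} Let $w_1(z)$ be the average of $w$ over $B(z,1)$. By Jensen's inequality, $w_1\lesssim_K1$ and $\int_{B(z,r)}w_1^{D/2}\lesssim_Kr^\alpha$ for $r\ge1$. The functions $\av u$ are essentially constant at unit scale, so in integrals against products of their powers we may replace $w$ by $w_1$. Using \eqref{LC} with $a=1$, Cauchy--Schwarz and Plancherel's theorem, we obtain
\begin{equation}\label{base}
\mathcal C(R)\lesssim_KR .
\end{equation}

\emph{The broad terms.} Let $D\le k\le d$. Then $w_1^k\lesssim_Kw_1^{D/2}$. Since $\alpha\ge d/2$,
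\[
[w_1]_{k,2R}\lesssim_K\sup_{1\le r\le2R}r^{\frac\alpha k-\frac{d-k}{2k}}\lesssim R^{\frac12+\frac1k(\alpha-\frac d2)}\le R^S .
\]
Apply \eqref{LC} with $a=2/k$ to each factor of a broad term. Translating $Ef_{\theta_i}$ amounts to multiplying $f_{\theta_i}$ by a unimodular function. So Theorem \ref{multi}, with $s=k$, applies uniformly to the translates, and
\begin{equation}\label{broad}
\int w\prod_{i=1}^k\av{Ef_{\theta_i}}^{2/k}\lesssim_KR^{S+\eps}
\end{equation}
for each of the finitely many broad tuples.

\emph{The narrow terms.} Let $R\ge K^4$, and let $\tau$ have centre $\omega$. Put
\[
g(\eta)=K^{-n/2}f_\tau(\omega+\eta/K),\qquad \Lambda(x,t)=\Big(\frac{x+2tM\omega}K,\frac t{K^2}\Big).
\]
Then $\|g\|_2=\|f_\tau\|_2$ and $|Ef_\tau|=K^{-n/2}|Eg\circ\Lambda|$. Also $\det\Lambda=K^{-d-1}$ and $\|\Lambda\|\lesssim K^{-1}$. For $\zeta\in\R^d$ let $\Pi_\zeta=\Lambda^{-1}B(\zeta,K^2)$, and let $b=|B(0,K^2)|$. Define
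\[
\widetilde w(\zeta)=\Big(\frac1b\int_{\Pi_\zeta}w^{D/2}\Big)^{2/D}.
\]
Since $b^{-1}\int1_{\Pi_\zeta}(z)\,d\zeta=1$ for every $z$, H\"older's inequality on each $\Pi_\zeta$ gives
\begin{equation}\label{holder}
\int w\,\av{Ef_\tau}^2\le\int\widetilde w(\zeta)\Big(\frac1b\int_{\Pi_\zeta}\av{Ef_\tau}^p\Big)^{2/p}d\zeta .
\end{equation}

We have
\[
\frac1b\int_{\Pi_\zeta}W\Big(\frac{y-z}{K^2}\Big)dz\lesssim W\Big(\frac{\Lambda y-\zeta}{K^2}\Big).
\]
Indeed, the left side is always $O(1)$. If $\varrho=|\Lambda y-\zeta|/K^2\ge2$, then $|y-z|/K^2\gtrsim K\varrho$ for $z\in\Pi_\zeta$, so the left side is $O(K^{d+1}(K\varrho)^{-10d^2})$. Integrating this inequality against $|Ef_\tau(y)|^p\,dy$ yields
\begin{equation}\label{rescale}
\frac1b\int_{\Pi_\zeta}\av{Ef_\tau}^p\lesssim K^{d+1-\frac{np}2}\av{Eg}(\zeta)^p .
\end{equation}

The weight $\widetilde w$ is supported where $|t|\le R/K^2+K^2\le2R/K^2$. For $r\ge K^2$, the set $\Lambda^{-1}B(\zeta_0,2r)$ is covered by $O(K)$ balls of radius $Kr$. Hence
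\[
\int_{B(\zeta_0,r)}\widetilde w^{D/2}\le\int_{\Lambda^{-1}B(\zeta_0,2r)}w^{D/2}\lesssim K^{\alpha+1}r^\alpha,
\]
that is, $\{\widetilde w\}\lesssim K^{2(\alpha+1)/D}$. Together with \eqref{holder} and \eqref{rescale}, this gives
\begin{equation}\label{narrow}
\int w\,\av{Ef_\tau}^2\lesssim K^{\frac{2(d+1)}p-n+\frac{2(\alpha+1)}D}\,\mathcal C(2R/K^2)\,\|f_\tau\|_2^2 .
\end{equation}

\emph{Closing the induction.} Since $2/p=1-2/D$,
\[
\frac{2m}D+\frac{2(d+1)}p-n+\frac{2(\alpha+1)}D=2-\frac{2(d-m-\alpha)}D=2S .
\]
So \eqref{BN}, \eqref{broad} and \eqref{narrow} give
\[
\mathcal C(R)\le C_\eps'K^{2S+\eps}\,\mathcal C(2R/K^2)+C_KR^{S+\eps},\qquad R\ge K^4,
\]
with $C_\eps'$ independent of $K$. Choose $K$ so that $C_\eps'2^{S+\eps}K^{-\eps}\le\frac12$. Induction, starting from \eqref{base} for $R\le K^4$, yields $\mathcal C(R)\lesssim_KR^{S+\eps}$.

\subsection{Conclusion}
Given $\mu$, let $w(z)=\mu(B(z,1)\cap B(0,R))$. Then $w\le[\mu]_\alpha$, and $\int_{B(z,r)}w\lesssim[\mu]_\alpha r^\alpha$ for $r\ge1$. So $\{w\}\lesssim[\mu]_\alpha$. Since $\sup_{B(z,1)}|Ef|\lesssim\av{Ef}(z)$,
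\[
\int_{B(0,R)}|Ef|^2\,d\mu\lesssim\int w\,\av{Ef}^2\lesssim_\eps R^{S+\eps}[\mu]_\alpha\|f\|_2^2 .
\]
This is \eqref{fractal}.

Finally, let $\mu$ be a probability measure on the unit ball, and let $\mu_R$ be its image under $z\mapsto Rz$. Then $[\mu_R]_\alpha\le R^{-\alpha}c_\alpha(\mu)$. By duality, Cauchy--Schwarz and \eqref{fractal},
\[
\int_{\mathbb H^{d-1}_m}|\widehat\mu(R\xi)|^2\,d\sigma(\xi)
\lesssim\sup_{\|f\|_2=1}\Big|\int Ef\,d\mu_R\Big|^2
\le\sup_{\|f\|_2=1}\int|Ef|^2\,d\mu_R
\lesssim_\eps R^{S-\alpha+\eps}c_\alpha(\mu).
\]
This proves \eqref{new}. Equality for $d-m-1\le\alpha\le d-m$ follows from \eqref{upper}, which for $m=0$ is \cite[Theorem 1.2(a)]{Du}. \qed

\end{document}
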